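# Local structure of algebraic stacks and existence of moduli spaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an algebraic stack with affine stabilizers is étale locally of the form $[\operatorname{Spec}A/\mathrm{GL}_N]$ at every point with geometrically reductive stabilizer, over an arbitrary base. This proves a conjecture of Alper and Halpern-Leistner. It follows that the Alper–Halpern-Leistner–Heinloth criterion for the existence of separated moduli spaces holds in positive and mixed characteristic. The main new tool is a uniform vanishing theorem for tensor products with Steinberg modules.

## 1. Introduction

Grothendieck existence theorems on stacks, such as Lim's theorem for complexes [Lim], are a first step in constructing moduli spaces without geometric invariant theory. The last step is to pass from a moduli stack to a moduli space. It rests on knowing that the stack is étale locally *fundamental*, that is, of the form $[\operatorname{Spec}A/\mathrm{GL}_N]$.

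### What was known

Alper, Hall and Rydh proved such a local structure theorem at points with *linearly* reductive stabilizer [AHR1, AHR2]. With Halpern-Leistner they extended it to cohomologically affine fundamental substacks [AHHLR]. In characteristic $p$, the identity component of a linearly reductive group is of multiplicative type, so these results exclude even the stabilizer $\mathrm{GL}_2$.

Alper, Halpern-Leistner and Heinloth [AHLH] used local structure to characterize the stacks that have a separated moduli space in characteristic $0$. In other characteristics their theorem takes the local structure as a hypothesis.

Alper, Hall and Lim [AHL] studied Grothendieck existence for reductive quotient stacks in order to remove this hypothesis. They pointed out that deformation theory would remain an obstacle. The local structure theorem for reductive stabilizers is Conjecture 6.15 of [AH]. It is recorded there as known only for linearly reductive or finite discrete stabilizers, and as open even for $[Y/\mathrm{GL}_n]$ with $Y$ a quasi-projective variety.

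### New results

An affine group scheme $H$ of finite type over a field $k$ is *geometrically reductive* if $(H_{\bar k})^0_{\rm red}$ is reductive. Equivalently, $BH$ is adequately affine [Alp]. The group need not be smooth or connected.

**Theorem A (local structure).** *Let $\mathcal X$ be an algebraic stack with affine stabilizers, quasi-separated and locally of finite presentation over a quasi-separated algebraic space $S$. Let $x\in|\mathcal X|$ be a point with geometrically reductive stabilizer and residual gerbe $\mathcal G_x$. Then there is an étale morphism*
$$f:\mathcal W=[\operatorname{Spec}A/\mathrm{GL}_N]\longrightarrow\mathcal X$$
*such that $\mathcal W\times_{\mathcal X}\mathcal G_x\to\mathcal G_x$ is an isomorphism. If $\mathcal X$ has affine diagonal, $f$ can be chosen affine.*

This proves [AH, Conjecture 6.15]. At closed points the hypothesis on the stabilizer is also necessary, by Matsushima's theorem. Theorem 5.1 gives a version along closed substacks.

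For a discrete valuation ring $R$ with uniformizer $\pi$, put
$$\Theta_R=[\operatorname{Spec}R[t]/\mathbb G_m],\qquad \overline{ST}_R=[\operatorname{Spec}(R[s,t]/(st-\pi))/\mathbb G_m],$$
where $s,t$ have weights $1,-1$. A stack over $S$ is *$\Theta$-reductive*, respectively *$\mathsf S$-complete*, if $S$-morphisms to it extend uniquely across the closed point of $\Theta_R$, respectively $\overline{ST}_R$, for all $R$ over $S$.

**Theorem B (existence of moduli spaces).** *Let $\mathcal X$ be an algebraic stack with affine diagonal, of finite type over a noetherian scheme $S$. Then $\mathcal X$ has an adequate moduli space separated over $S$ if and only if $\mathcal X$ is $\Theta$-reductive and $\mathsf S$-complete over $S$. This space is proper over $S$ if and only if $\mathcal X\to S$ also satisfies the existence part of the valuative criterion for properness.*

**Corollary C.**

1. *Let $\mathcal X$ have affine diagonal, and let $\mathcal X\to X$ be an adequate moduli space morphism of finite type, with $X$ noetherian. Then étale locally on $X$ it has the form $[\operatorname{Spec}A/\mathrm{GL}_N]\to\operatorname{Spec}A^{\mathrm{GL}_N}$.*
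2. *If moreover $X$ is the spectrum of a complete local ring, then $\mathcal X$ is fundamental. It satisfies Grothendieck's existence theorem along every nonempty closed substack of its closed fibre.*
3. *Let an affine group scheme $H$ of finite type over a field $k$ act on a separated algebraic space $Y$ of finite type over $k$. Let $y\in Y(k)$ have geometrically reductive stabilizer. Then there are an affine $H$-scheme $U$ and an equivariant étale map $U\to Y$ that is an isomorphism over the orbit of $y$.*

Part (1) answers a question raised in [AH, §3]. All these results rest on the following theorem. Here $\mathrm{St}_r$ is the $r$th Steinberg module and $\nabla(\lambda)$ is the dual Weyl module of highest weight $\lambda$.

**Theorem D (uniform vanishing).** *Let $G$ be a split simply connected semisimple group over $\mathbb F_p$. Let $R$ be a noetherian $\mathbb F_p$-algebra, and $A$ a finitely generated commutative $R$-algebra with an $R$-linear $G$-action. Let $M$ be a finitely generated $A$-module with compatible $G$-action. Then for all sufficiently large $r$,*
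$$H^i(G,\mathrm{St}_r\otimes M\otimes\nabla(\lambda))=0\quad\text{for all }i>0\text{ and all dominant }\lambda .$$

For finite-dimensional $M$ this is classical. The point is that one $r$ works for the whole infinite-dimensional module $M$.

### Method

Let $\mathcal I$ be the ideal of a closed residual gerbe. The obstructions to extending a vector bundle $\mathcal F$ from the gerbe to its infinitesimal neighbourhoods lie in the groups $H^2(\mathcal End(\mathcal F)\otimes\mathcal I^j/\mathcal I^{j+1})$. In characteristic $p$ these need not vanish. However, $\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$ is a finitely generated algebra. By Theorem D, replacing $\mathcal F$ with $\mathcal F\otimes\mathrm{St}_r$ kills all these groups at once. The same device lifts equivariant generators of algebras and modules.

With this in hand we follow the plan of [AHR1, AHR2]: effectivize the formal neighbourhood, apply Tannaka duality, and algebraize as in [CJ].

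The proof of Theorem D uses the degeneration of Grosshans [Gr] and Mathieu [Ma], together with a Frobenius twist of its hull. This technique comes from van der Kallen's work on cohomological finite generation [vdK1, SK].

## 2. Conventions and quoted results

Outside §3, $G$ denotes a general linear group over $\mathbb Z$, and $G$-modules are rational. A *lattice* is a $G$-module that is free of finite rank over $\mathbb Z$. Every finite subset of a $G$-module lies in the image of a lattice [Se, Propositions 2 and 3]. Actions on algebras over a base ring are linear over that ring.

An $(A,G)$-module is an $A$-module with compatible $G$-action. It is *finite* if it is finitely generated over $A$. The $(A,G)$-modules are the quasi-coherent sheaves on $[\operatorname{Spec}A/G]$, and sheaf cohomology is $H^i(G,-)$.

A ring or stack is *equicharacteristic* if it lies over $\mathbb Q$ or over some $\mathbb F_p$. As in [AHR2], étale morphisms of stacks need not be representable.

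If $\mathcal X_0\subset\mathcal X$ is a closed substack with ideal $\mathcal I$, then $\mathcal X_j$ is the substack defined by $\mathcal I^{j+1}$. A noetherian stack $\mathcal X$ is *coherently complete* along $\mathcal X_0$, or satisfies Grothendieck's existence theorem along it, if $\operatorname{Coh}\mathcal X\to\varprojlim\operatorname{Coh}\mathcal X_j$ is an equivalence.

We use the following results.

**(T1) Geometric reductivity** ([FK], [Alp, §9]). If $B\to B'$ is a surjection of rings with $G$-action, then every element of $B'^G$ has a power that lifts to $B^G$.

Let $\mathcal W_0$ be a closed substack of $[\operatorname{Spec}B/G]$, and let $Z$ be a closed subset disjoint from it. By (T1), some $h\in B^G$ equals $1$ on $\mathcal W_0$ and vanishes on $Z$. Inverting $h$ removes $Z$, keeps $\mathcal W_0$, and keeps the stack fundamental. We call this *shrinking around $\mathcal W_0$*.

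**(T2) Finiteness** ([FK], [vdK2, Theorem 10.5]). Let $A$ be a finitely generated algebra with $G$-action over a noetherian ring $\Lambda$. Then $A^G$ is finitely generated over $\Lambda$. For every finite $(A,G)$-module $M$, each $H^i(G,M)$ is a finite $A^G$-module.

**(T3) Affineness** ([Alp, Theorems 4.3.1 and 9.4.1]). An algebraic space that is affine over a fundamental stack is an affine scheme. A closed subgroup $H\subset\mathrm{GL}_N$ over a field is geometrically reductive if and only if $\mathrm{GL}_N/H$ is affine.

**(T4) Tannaka duality** ([HR, Theorem 1.1]; see [AHR2, §1]). Let $\mathcal Z$ be of finite type over an excellent ring, noetherian, and coherently complete along $\mathcal Z_0$. Let $\mathcal X$ be noetherian with affine stabilizers. Then $\operatorname{Hom}(\mathcal Z,\mathcal X)\to\varprojlim\operatorname{Hom}(\mathcal Z_j,\mathcal X)$ is an equivalence.

**(T5) Approximation.** Let $C_0$ be an excellent ring and $R$ its completion along an ideal $\mathfrak a$. Then $R$ is excellent [KS]. Let $F$ be a functor from $C_0$-algebras to sets that commutes with filtered colimits. Given $\xi\in F(R)$ and $m\ge1$, there are an étale $C_0$-algebra $C$ with $C/\mathfrak a^mC=C_0/\mathfrak a^m$ and an element of $F(C)$ having the same image as $\xi$ in $F(C_0/\mathfrak a^m)$.

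Indeed, $C_0\to R$ is regular, so Popescu's theorem defines $\xi$ over a smooth $C_0$-algebra. The map from that algebra to $C_0/\mathfrak a^m$ lifts to such a $C$ [St, Tags 07GC, 07M7].

**(T6) Perturbing a presentation** ([CJ, §3]; [St, Tags 07VE, 07VF]). Let $J$ be an ideal in the Jacobson radical of a noetherian ring. Let $F_2\xrightarrow{\beta}F_1\xrightarrow{\alpha}F_0$ be an exact sequence of finite modules. There is an $m$ with the following property. If $\alpha'\equiv\alpha$ and $\beta'\equiv\beta$ modulo $J^m$, and $\alpha'\beta'=0$, then $\operatorname{gr}_J\operatorname{coker}\alpha'\cong\operatorname{gr}_J\operatorname{coker}\alpha$ as graded modules.

## 3. Uniform vanishing

In this section $G$ is as in Theorem D. Until §3.4 we work over $k=\overline{\mathbb F}_p$.

Fix a split maximal torus $T$. Let $B$ be the Borel subgroup of the negative roots, and $U$ the unipotent subgroup of the positive roots. For dominant $\lambda$, the module $\nabla(\lambda)=\operatorname{Ind}_B^G\lambda$ has simple socle $L(\lambda)$, generated by its highest weight vector. Put $\mathrm{St}_r=\nabla((p^r-1)\rho)$, where $\rho$ is half the sum of the positive roots. Write $M^{[s]}$ for the $s$th Frobenius twist and $G_s$ for the $s$th Frobenius kernel.

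Call a $G$-module $M$, of any dimension, *good* if $H^i(G,M\otimes\nabla(\lambda))=0$ for all $i>0$ and all dominant $\lambda$. We use the same word for Levi subgroups. We need these standard facts from [J, Part II].

* **(R1)** $R^i\operatorname{Ind}_B^G\lambda=0$ for $i>0$ and dominant $\lambda$ (Kempf; 4.5).
* **(R2)** A finite-dimensional module is good if and only if it has a filtration with quotients $\nabla(\lambda)$. Such modules are preserved by tensor products and by restriction to Levi subgroups (4.16, 4.21, 4.24). Hence the tensor product of any good module with a finite-dimensional good module is good.
* **(R3)** $\mathrm{St}_r$ is simple, self-dual and projective over $G_r$. Moreover $\mathrm{St}_s\otimes\nabla(\lambda)^{[s]}\cong\nabla((p^s-1)\rho+p^s\lambda)$, so $\mathrm{St}_{s+r}\cong\mathrm{St}_s\otimes\mathrm{St}_r^{[s]}$ (3.18, 3.19, 10.2).
* **(R4)** Multiplication $\nabla(\lambda)\otimes\nabla(\mu)\to\nabla(\lambda+\mu)$ is surjective (14.20).
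* **(R5)** A finite-dimensional module is *tilting* if it and its dual are good. For a connected reductive group, the indecomposable tilting modules are classified by their highest weights, and every dominant weight occurs (Chapter E).

### 3.1. Stably good modules

Call $M$ *stably good* if $\mathrm{St}_r\otimes M$ is good for some $r$.

**Lemma 3.1.**

(a) *If $\mathrm{St}_r\otimes M$ is good, then so is $\mathrm{St}_s\otimes M$ for all $s\ge r$.*

(b) *Stably good modules are closed under summands, extensions and cokernels of injections. If $M$ has an exhaustive increasing filtration indexed by $\mathbb N$ and $\operatorname{gr}M$ is stably good, then so is $M$.*

(c) *If $Q$ has finitely many distinct weights and $M$ is stably good, then $Q$ and $M\otimes Q$ are stably good.*

(d) *If $M$ is stably good and is a direct sum of finite-dimensional modules, then $M^{[s]}$ is stably good.*

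*Proof.* (a) Any finite-dimensional $E$ is a summand of $E\otimes E^*\otimes E$, by coevaluation and evaluation. So $\mathrm{St}_r$ is a summand of $\mathrm{St}_r^{\otimes3}$. Tensoring with $\mathrm{St}_{s-r}^{[r]}\otimes M$ shows that $\mathrm{St}_s\otimes M$ is a summand of $(\mathrm{St}_s\otimes\mathrm{St}_r)\otimes(\mathrm{St}_r\otimes M)$. This is good by (R2).

(b) Use (a), long exact sequences, and the fact that cohomology commutes with filtered colimits.

(c) We have $\mathrm{St}_r\otimes Q=\operatorname{Ind}_B^G((p^r-1)\rho\otimes Q)$. For large $r$, all weights of $(p^r-1)\rho\otimes Q$ are dominant. Filter this $B$-module by weights and apply (R1). This gives a finite filtration of $\mathrm{St}_r\otimes Q$ whose quotients are direct sums of modules $\nabla(\lambda)$. Thus $\mathrm{St}_r\otimes Q$ and $(\mathrm{St}_r\otimes M)\otimes(\mathrm{St}_r\otimes Q)\otimes\mathrm{St}_r$ are good for large $r$. The latter has $\mathrm{St}_r\otimes M\otimes Q$ as a summand.

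(d) We have $\mathrm{St}_{s+r}\otimes M^{[s]}\cong\mathrm{St}_s\otimes(\mathrm{St}_r\otimes M)^{[s]}$. Apply (R2) and (R3) to each finite-dimensional summand. ∎

**Lemma 3.2.** *Let $P\supset B$ be the parabolic subgroup attached to a set $I$ of simple roots, and let $F$ be a finite-dimensional $P$-module. There are $r$ and $c$ such that $\mathrm{St}_r\otimes\operatorname{Ind}_P^G(F\otimes\mu)$ is good for every character $\mu$ of $P$ with $\langle\mu,\alpha^\vee\rangle\ge c$ for all simple $\alpha\notin I$.*

*Proof.* Let $L\supset T$ be the Levi subgroup of $P$. Let $\mathrm{St}^L_r=\nabla_L((p^r-1)\rho)$ be its Steinberg module, which is simple and hence tilting. As in Lemma 3.1(c), choose $r$ so that $\mathrm{St}^L_r\otimes F$ is good for $L$.

*We claim that $\mathrm{St}_r\otimes F$ is good for $L$.* By (R2) and (R3), $\mathrm{St}_r|_L$ is tilting. Let $T_L(\nu)$ be an indecomposable summand, with highest weight $\nu$, and let $\alpha\in I$.

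By (R3), $T_L(\nu)$ is free over the distribution algebra of the $r$th Frobenius kernel of the root group $U_\alpha$. This is a local algebra whose socle has weight $(p^r-1)\alpha$. The highest weight vector is $U_\alpha$-invariant, so it lies in the image of this socle. Hence $\nu-(p^r-1)\alpha$ is a weight of $T_L(\nu)$. Its reflection
$$\nu+\bigl(p^r-1-\langle\nu,\alpha^\vee\rangle\bigr)\alpha$$
is also a weight, so $\langle\nu,\alpha^\vee\rangle\ge p^r-1$. (Compare [J, II.E.8].)

Thus $\nu'=\nu-(p^r-1)\rho$ is dominant for $L$. The tilting module $\mathrm{St}_r^L\otimes T_L(\nu')$ has highest weight $\nu$, so it has $T_L(\nu)$ as a summand. Therefore $T_L(\nu)\otimes F$ is a summand of the good module $(\mathrm{St}_r^L\otimes F)\otimes T_L(\nu')$. This proves the claim.

Choose a cocharacter that pairs to zero with $I$ and positively with the other simple roots. Its weights filter the $P$-module $\mathrm{St}_r\otimes F$. The unipotent radical of $P$ acts trivially on the quotients, and they are $L$-summands of $\mathrm{St}_r\otimes F$. By the claim, $\mathrm{St}_r\otimes F$ has a finite $P$-filtration with quotients $\nabla_L(\nu_j)=R\operatorname{Ind}_B^P\nu_j$, where the $\nu_j$ are dominant for $L$.

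Choose $c$ so that all $\nu_j+\mu$ are dominant for $G$ whenever $\mu$ is as in the statement. Then
$$R\operatorname{Ind}_P^G(\nabla_L(\nu_j)\otimes\mu)=R\operatorname{Ind}_B^G(\nu_j+\mu)=\nabla(\nu_j+\mu).$$
So $\mathrm{St}_r\otimes\operatorname{Ind}_P^G(F\otimes\mu)=\operatorname{Ind}_P^G(\mathrm{St}_r\otimes F\otimes\mu)$ is filtered by the modules $\nabla(\nu_j+\mu)$. ∎

### 3.2. Multicones over flag varieties

Given dominant weights $\lambda_1,\dots,\lambda_m$, form the multigraded section ring
$$D=D(\lambda_1,\dots,\lambda_m)=\bigoplus_{a\in\mathbb N^m}\nabla(a\cdot\lambda),\qquad a\cdot\lambda=\sum_i a_i\lambda_i .$$
By (R4), it is generated by the pieces $D_{e_i}=\nabla(\lambda_i)$.

**Proposition 3.3.** *Every finite $\mathbb N^m$-graded $(D,G)$-module $N$ is stably good.*

*Proof.* We use induction on $m$. The case $m=0$ is Lemma 3.1(c).

Let $I$ be the set of simple roots $\alpha$ with $\langle\lambda_i,\alpha^\vee\rangle=0$ for all $i$, and let $P$ be the corresponding parabolic subgroup. The line bundle on $G/P$ given by $\sum\lambda_i$ is ample, and it is very ample by (R4). So the linear systems $D_{e_i}$ embed $G/P$ in a product of projective spaces, with multihomogeneous coordinate ring $D$.

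The module $N$ defines an equivariant coherent sheaf $\widetilde N$ on $G/P$. It corresponds to a finite-dimensional $P$-module $F$. The natural $G$-map
$$N_a\longrightarrow H^0(G/P,\widetilde N(a))=\operatorname{Ind}_P^G(F\otimes a\cdot\lambda)$$
is bijective when all $a_i$ are large. To see this, take a finite multigraded free resolution of $N$ over $\bigotimes_i\operatorname{Sym}D_{e_i}$ and use the cohomology of line bundles on the product of projective spaces.

For simple $\alpha\notin I$ we have $\langle a\cdot\lambda,\alpha^\vee\rangle\ge\min_ia_i$. By Lemma 3.2, there is a $c$ such that $\bigoplus_{\min a_i\ge c}N_a$ is stably good.

The sum of the remaining $N_a$ is, as a $G$-module, a summand of the finite direct sum of the slices
$$N^{i,j}=\bigoplus_{a:\,a_i=j}N_a\qquad(1\le i\le m,\ 0\le j<c).$$
By (R4), $N^{i,j}$ is a finite graded module over the ring obtained from $D$ by omitting $\lambda_i$. It is stably good by induction. ∎

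**Corollary 3.4.** *For every $s$, every finite $(D^{[s]},G)$-module $M$ is stably good.*

*Proof.* Choose a finite-dimensional $G$-submodule $W$ generating $M$. Order $\mathbb N^m$ by total degree and then lexicographically. This order is compatible with addition and has the order type of $\mathbb N$. Filter $M$ by the $G$-submodules $\sum_{b\le a}D^{[s]}_bW$. The associated graded module is an $\mathbb N^m$-graded $D^{[s]}$-module generated by $W$. By Lemma 3.1(b), we may assume $M$ is graded.

The socle series of $M$ as a $G_s$-module is finite, since $G_s$ is a finite group scheme. Its terms are graded $G$-submodules. They are also $D^{[s]}$-submodules, because $G_s$ acts trivially on $D^{[s]}$. So we may assume $M$ is semisimple over $G_s$. Then, by [J, II.3.15–3.16],
$$M\cong\bigoplus_\nu L(\nu)\otimes\operatorname{Hom}_{G_s}(L(\nu),M)$$
as $G$-modules, where $\nu$ runs over the finitely many $p^s$-restricted weights.

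Each $\operatorname{Hom}_{G_s}(L(\nu),M)$ is a graded $(D^{[s]},G)$-submodule of $L(\nu)^*\otimes M$, so it is finite. Since $G_s$ acts trivially on it, it equals $N_\nu^{[s]}$ for a finite graded $(D,G)$-module $N_\nu$. Now apply Proposition 3.3 and Lemma 3.1(d), (c). ∎

### 3.3. Symmetric algebras

**Proposition 3.5.** *For every finite-dimensional $G$-module $V$, the algebra $A=\operatorname{Sym}V$ is stably good.*

*Proof.* We show that the Grosshans degeneration $\operatorname{gr}A$ is a finite module over some $D^{[s]}$. Corollary 3.4 and Lemma 3.1(b) then finish the proof. The facts about $\operatorname{gr}A$ go back to [Gr, Ma], and we recall the arguments.

*The degeneration.* Define the height of a weight $\lambda$ to be $\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle$. Let $A_{\le j}$ be the largest $G$-submodule of $A$ whose weights all have height at most $j$. This is an exhaustive multiplicative filtration with $A_{\le-1}=0$.

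A weight vector of height $j$ in $A_{\le j}$ is $U$-invariant. Conversely, a $U$-invariant vector of weight $\lambda$ generates a submodule whose weights are at most $\lambda$. So the height $j$ part of $\operatorname{gr}_jA$ is the height $j$ part of $A^U$.

Projection onto these parts gives a $B$-equivariant ring map $\operatorname{gr}A\to A^U$, where $B$ acts on $A^U$ through $T$. Frobenius reciprocity gives a map of graded $G$-algebras
$$\operatorname{gr}A\longrightarrow H:=\operatorname{Ind}_B^G(A^U).$$
It is injective. Indeed, its kernel in degree $j$ has no weight of height $j$, so the preimage of that kernel in $A_{\le j}$ lies in $A_{\le j-1}$. The module $H$ is the sum of the modules $\nabla(\lambda)\otimes(A^U)_\lambda$, and by construction $\operatorname{gr}A$ contains the highest weight space of each.

The algebra $A^U$ is finitely generated [Gr]. Choose generators that are weight vectors, of dominant weights $\lambda_1,\dots,\lambda_m$. The surjection $k[x_1,\dots,x_m]\to A^U$ splits as a map of $T$-modules. Inducing it gives a surjection of $G$-algebras $D=D(\lambda_1,\dots,\lambda_m)\to H$. This surjection sends each $L(\lambda_i)\subset D_{e_i}$ into $\operatorname{gr}A$.

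*Frobenius powers.* Let $\lambda\neq0$ be dominant. Put $C=\bigoplus_j\nabla(j\lambda)$, and let $C'$ be the subalgebra generated by $L(\lambda)$. Then $\operatorname{Spec}C$ is the affine cone over a flag variety $G/P$. The linear system $L(\lambda)$ is nonzero and $G$-stable, so it has no base points. Hence $C$ is finite over $C'$, and the equivariant map from $G/P$ to projective space defined by $L(\lambda)$ is finite.

The reduced stabilizer of the image of the base point is a parabolic subgroup that contains $P$ and has the same dimension. It therefore equals $P$. So $\operatorname{Spec}C\to\operatorname{Spec}C'$ is finite and bijective on $k$-points, hence a universal homeomorphism. Thus every element of $C$ has a $p^s$th power in $C'$ for some $s$ [St, Tag 0CNF].

Apply this to bases of the spaces $\nabla(\lambda_i)$; the case $\lambda_i=0$ is trivial. We obtain an $s$ with $H^{p^s}\subset\operatorname{gr}A$. The relative Frobenius $D^{[s]}\to D$ is a finite map of $G$-algebras, and its composite with $D\to H$ lands in $\operatorname{gr}A$. So $\operatorname{gr}A$ is a submodule of the finite $(D^{[s]},G)$-module $H$. ∎

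### 3.4. Proof of Theorem D

We now work over $\mathbb F_p$, and call a module stably good if its extension to $k$ is. By Lemma 3.1(a), we must show that $M$ is stably good.

The algebra $A$ is an equivariant quotient of $R\otimes\operatorname{Sym}V$ for some finite-dimensional $V$. So assume $A=R\otimes\operatorname{Sym}V$. Choose a finite-dimensional $G$-submodule $W$ generating $M$, and filter $M$ by $R\cdot\operatorname{Sym}^{\le j}V\cdot W$. By Lemma 3.1(b), we may assume $M$ is graded.

Let $d=\dim V$. There is an exact sequence of finite graded $(A,G)$-modules
$$0\to K\to A\otimes W_{d}\to\dots\to A\otimes W_0\to M\to0$$
with each $W_i$ finite-dimensional over $\mathbb F_p$. Each $A\otimes W_i=\operatorname{Sym}V\otimes(R\otimes W_i)$ is stably good, by Proposition 3.5 and Lemma 3.1(c).

By Hilbert's syzygy theorem, $K$ is projective over $\operatorname{Sym}V$. It is graded and bounded below, so it is graded free. Filter $K$ by the $\operatorname{Sym}V$-submodules generated in degrees at most $j$. The quotients are equivariantly isomorphic to $\operatorname{Sym}V\otimes(K/VK)_j$.

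Since $K/VK$ is a finite $R$-module, it has finitely many degrees and finitely many weights. So $K$ is stably good. Taking successive cokernels shows that $M$ is stably good. ∎

The rest of the paper uses only the following consequence.

**Corollary 3.6.** *Let $A$ be an equicharacteristic, finitely generated algebra with $\mathrm{GL}_n$-action over a noetherian ring $\Lambda$. For every finite $(A,\mathrm{GL}_n)$-module $M$ there is a nonzero lattice $E$ such that*
$$H^i(\mathrm{GL}_n,\operatorname{End}(E)\otimes M)=0\quad\text{for all }i>0.$$

*Proof.* In characteristic $0$, or if $n=1$, take $E=\mathbb Z$. Otherwise let $E$ be the dual Weyl module over $\mathbb Z$ of highest weight $(p^r-1)(n-1,\dots,1,0)$. Then $\operatorname{End}(E)/p\cong\mathrm{St}_r\otimes\mathrm{St}_r$ over $\mathrm{SL}_n$. Apply Theorem D with $R=\Lambda/p$ and $\lambda=(p^r-1)\rho$, and use $H^i(\mathrm{GL}_n,-)=H^i(\mathrm{SL}_n,-)^{\mathbb G_m}$. ∎

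## 4. Lifting and coherent completeness

From now on $G$ is again a general linear group over $\mathbb Z$.

**Lemma 4.1.** *Let $\dots\to M_1\to M_0$ be surjections of $G$-modules, and put $K_j=\ker(M_{j+1}\to M_j)$. Suppose $\bigoplus_jK_j$ is a finite $(A,G)$-module for some $A$ as in Corollary 3.6. Let $V_0\to M_l$ be a $G$-map from a lattice. Then there is a surjection of lattices $V\to V_0$ such that $V\to M_l$ lifts to a compatible system of $G$-maps $V\to M_j$.*

*Proof.* Apply Corollary 3.6 to $V_0^*\otimes\bigoplus K_j$ to obtain $E$. Put $V=\operatorname{End}(E)^*\otimes V_0$. Evaluation at $\mathrm{id}_E$ gives a surjection $V\to V_0$. The obstruction to lifting a $G$-map $V\to M_j$ to $M_{j+1}$ lies in $H^1(G,V^*\otimes K_j)$. This group vanishes for every $j$. ∎

Versions of the next proposition are known, and we claim no novelty for it. See [AHL], arXiv:2607.11763 (§3.2) and arXiv:2611.00220 (§4.4). We give a short proof of the form we need.

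**Proposition 4.2.** *Let $A$ be a ring with $G$-action, finitely generated over the noetherian ring $R=A^G$. Let $J\subset A$ be a $G$-stable ideal. Suppose that $A/J$ is equicharacteristic and that $R$ is complete along $\mathfrak a=J^G$. Then $[\operatorname{Spec}A/G]$ is coherently complete along $[\operatorname{Spec}(A/J)/G]$.*

*Proof. Full faithfulness.* Let $M$ be a finite $(A,G)$-module, and put $H^i_j=H^i(G,J^jM)$. Apply (T2) to the Rees algebra $\bigoplus_j J^j$. It shows that $\bigoplus_j(J^j)^G$ is generated over $R$ in degrees $1,\dots,d$ for some $d$, and that $\bigoplus_jH^i_j$ is a finite module over it. So for fixed $i$ and large $j$,
$$H^i_j=\sum_{e=1}^d(J^e)^G\cdot H^i_{j-e}.$$
For $a\in(J^e)^G$, the composite $J^{j-e}M\xrightarrow{a}J^jM\subset J^{j-e}M$ is multiplication by the element $a$ of $\mathfrak a$. Hence the transition map $H^i_j\to H^i_{j-d}$ has image in $\mathfrak aH^i_{j-d}$ for large $j$. Iterating, for all $j$ and $l$ we get
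$$\operatorname{im}(H^i_{j'}\to H^i_j)\subset\mathfrak a^lH^i_j\qquad\text{for }j'\gg0.\tag{4.1}$$

Each $H^i_j$ is a finite $R$-module, so it is $\mathfrak a$-adically complete and separated. For $i=1$, (4.1) gives $\varprojlim H^1_j=0$. For $i=0$, it shows that the submodules $(J^jM)^G\supset\mathfrak a^jM^G$ define the $\mathfrak a$-adic topology on $M^G$. Take the limit of the exact sequences
$$0\to M^G/(J^jM)^G\to(M/J^jM)^G\to H^1_j .$$
This gives $M^G\cong\varprojlim(M/J^jM)^G$.

Any finite $(A,G)$-module $M'$ has a presentation $A\otimes V_1\to A\otimes V_0\to M'\to0$ with lattices $V_i$. Applying the formula just proved to the modules $V_i^*\otimes M$ gives
$$\operatorname{Hom}_{A,G}(M',M)\cong\varprojlim\operatorname{Hom}_{A,G}(M',M/J^jM).$$

*Essential surjectivity.* Let $(M_j)$ be a system of finite $(A/J^{j+1},G)$-modules with $M_{j+1}/J^{j+1}M_{j+1}=M_j$. The module $\bigoplus_jJ^jM_j$ is finite over $\operatorname{gr}_JA$, which is equicharacteristic. By Lemma 4.1, there are a lattice $V$ and compatible maps $A\otimes V\to M_j$ that are surjective for $j=0$. By Nakayama's lemma they are all surjective.

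By the Artin–Rees lemma, such systems form an abelian category, with cokernels computed termwise. Apply the same argument to the kernel of our surjection. This exhibits $(M_j)$ as the cokernel of a map between the completions of modules $A\otimes V'$ and $A\otimes V$. By full faithfulness, it comes from a map $A\otimes V'\to A\otimes V$. The cokernel of that map algebraizes $(M_j)$. ∎

## 5. Neighbourhoods of fundamental substacks

**Theorem 5.1.** *Let $\mathcal X$ be a quasi-separated algebraic stack with affine stabilizers, of finite type over an excellent ring $\Lambda$. Let $\mathcal X_0\subset\mathcal X$ be a closed substack that is fundamental and equicharacteristic. Then there are a fundamental stack $\mathcal W$ and an étale morphism $f:\mathcal W\to\mathcal X$ such that $\mathcal W\times_{\mathcal X}\mathcal X_0\to\mathcal X_0$ is an isomorphism.*

The stack $\mathcal X$ itself may have mixed characteristic.

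*Proof.* Let $\mathcal I$ be the ideal of $\mathcal X_0$.

**Step 1. Compatible quotient presentations of the $\mathcal X_j$.**

Write $\mathcal X_0=[\operatorname{Spec}A'/\mathrm{GL}_n]$. The sheaf $\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$ corresponds to a finitely generated $A'$-algebra $\Gamma$ with $\mathrm{GL}_n$-action. Let $Q=\mathbb Z\oplus\mathbb Z^n$ be the sum of the trivial and standard representations. Apply Corollary 3.6 to the $\Gamma$-module $\operatorname{End}(Q)\otimes\Gamma$ to obtain a lattice $E$. Let $\mathcal F_0$ be the vector bundle on $\mathcal X_0$ associated with $E\otimes Q$. Then
$$H^2(\mathcal X_0,\mathcal End(\mathcal F_0)\otimes\mathcal I^j/\mathcal I^{j+1})=0\qquad\text{for all }j.$$

The obstruction to extending a lift of $\mathcal F_0$ from $\mathcal X_{j-1}$ to $\mathcal X_j$ lies in this group. So $\mathcal F_0$ extends to compatible vector bundles $\mathcal F_j$ on all the $\mathcal X_j$. Let $N$ be their rank, put $G=\mathrm{GL}_N$, and let $Y_j\to\mathcal X_j$ be their frame bundles.

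The representation $E\otimes Q=E\oplus(E\otimes\mathbb Z^n)$ is faithful over every ring. So $Y_j$ has trivial stabilizers and is an algebraic space. By (T3), $Y_0$ is an affine scheme. Hence so are its nilpotent thickenings $Y_j$. We obtain compatible presentations
$$\mathcal X_j=[\operatorname{Spec}A_j/G],$$
with $A_j$ finitely generated over $\Lambda$.

**Step 2. One ambient affine space.**

The module $\bigoplus_j\ker(A_{j+1}\to A_j)$ is an ideal in the finitely generated $A_0$-algebra corresponding to $\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$. So Lemma 4.1 applies to the system $(A_j)$. It gives a lattice $V$ and compatible $G$-maps $V\to A_j$ whose image generates $A_1$ as a $\Lambda$-algebra.

Put $P=\Lambda\otimes\operatorname{Sym}V$. The induced maps $P\to A_j$ are all surjective, because they are surjective modulo the square of the nilpotent ideal $\ker(A_j\to A_0)$. Let $J=\ker(P\to A_0)$. Then $JA_j=\ker(A_j\to A_0)$. Hence $J^{j+1}A_j=0$ and $A_{j+1}/J^{j+1}A_{j+1}=A_j$.

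**Step 3. Effectivity.**

By (T2), $C_0=P^G$ is finitely generated over $\Lambda$, so it is excellent. Let $R$ be its completion along $\mathfrak a=J^G$. For a $C_0$-algebra $C$, write $P_C=P\otimes_{C_0}C$.

By flatness, $(P_R)^G=R$ and $(JP_R)^G=\mathfrak aR$. Also $P_R/J^{j+1}P_R=P/J^{j+1}$. So Proposition 4.2 applies to $(P_R,JP_R)$. It algebraizes the system of surjections $P/J^{j+1}\to A_j$ to a map $P_R\to\hat A$ of finite $(P_R,G)$-modules. Its cokernel has zero completion, so it is zero. Thus $\hat A=P_R/K$ for a $G$-stable ideal $K$, and $\hat A/J^{j+1}\hat A=A_j$.

Put $\mathcal Z=[\operatorname{Spec}\hat A/G]$, so that $\mathcal Z_j=\mathcal X_j$. If the completion of a finite $(P_R,G)$-module $M$ is killed by $K$, then $K\otimes M\to M$ is zero, by faithfulness. So $\mathcal Z$ is coherently complete along $\mathcal Z_0$. It is of finite type over the excellent ring $R$.

By (T4), the inclusions $\mathcal X_j\to\mathcal X$ extend to a morphism
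$$\eta:\mathcal Z\to\mathcal X.$$
It is a morphism over $\Lambda$, since this can be checked on the $\mathcal Z_j$.

**Step 4. Algebraization.**

Choose lattices $V_1,V_2$ and an equivariant exact sequence
$$P_R\otimes V_2\xrightarrow{\beta}P_R\otimes V_1\xrightarrow{\alpha}P_R\to\hat A\to0.$$
For a $C_0$-algebra $C$, let $F(C)$ be the set of triples $(\alpha',\beta',\varphi)$ such that:

* $P_C\otimes V_2\xrightarrow{\beta'}P_C\otimes V_1\xrightarrow{\alpha'}P_C$ is a complex of $(P_C,G)$-modules;
* $\varphi$ is an isomorphism class of $\Lambda$-morphisms $[\operatorname{Spec}(\operatorname{coker}\alpha')/G]\to\mathcal X$.

The functor $F$ commutes with filtered colimits, because invariants do and because $\mathcal X$ is of finite presentation over $\Lambda$.

Let $\hat P$ be the $J$-adic completion of $P$. It is also the completion of $P_R$, so it is flat over $P_R$. Choose $m\ge2$ as in (T6) for the exact sequence given by $\beta$ and $\alpha$ over $\hat P$.

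Apply (T5) to $(\alpha,\beta,\eta)\in F(R)$. We obtain an étale $C_0$-algebra $C$ and a triple $(\alpha',\beta',f)\in F(C)$ that agrees with $(\alpha,\beta,\eta)$ modulo $\mathfrak a^m$. Put
$$B=\operatorname{coker}\alpha',\qquad\mathcal W=[\operatorname{Spec}B/G],\qquad\mathcal J=J\mathcal O_{\mathcal W},$$
and let $\mathcal W_j$ be defined by $\mathcal J^{j+1}$. We have $\mathfrak a^m\subset J^m$, and the $J$-adic completion of $P_C$ is again $\hat P$. Therefore:

(i) $\mathcal W_1=\mathcal X_1$, and $f|_{\mathcal W_1}$ is isomorphic to the inclusion into $\mathcal X$.

(ii) By (T6), $J^jB/J^{j+1}B\cong J^j\hat A/J^{j+1}\hat A$ as $A_0$-modules, for every $j$.

**Step 5. Étaleness.**

By (i), $\mathcal I\mathcal O_{\mathcal W}+\mathcal J^2=\mathcal J$. By Nakayama's lemma, the support of $\mathcal J/\mathcal I\mathcal O_{\mathcal W}$ misses $\mathcal W_0$. After shrinking around $\mathcal W_0$ we have $\mathcal J=\mathcal I\mathcal O_{\mathcal W}$. Then $\mathcal W\times_{\mathcal X}\mathcal X_0=\mathcal W_0\cong\mathcal X_0$.

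On $\mathcal W_0=\mathcal X_0$, the morphism $f$ induces surjections
$$\mathcal I^j/\mathcal I^{j+1}\longrightarrow\mathcal J^j/\mathcal J^{j+1}.\tag{5.1}$$
By (ii), the source and target pull back to isomorphic finite $A_0$-modules. A surjective endomorphism of a finite module is bijective, so the maps (5.1) are isomorphisms.

The locus where $f$ is relatively Deligne–Mumford is open and contains $\mathcal W_0$. Shrink $\mathcal W$ into it. Take a smooth affine chart $U\to\mathcal X$ and an étale affine chart $U'\to\mathcal W\times_{\mathcal X}U$. The base change of $U'\to U$ to $\mathcal X_0$ is étale. By (5.1) and the local criterion for flatness, $U'\to U$ is flat, hence étale, at every point over $\mathcal X_0$. So the étale locus of $f$ is an open neighbourhood of $\mathcal W_0$. Shrinking once more finishes the proof. ∎

## 6. Proof of Theorem A

We first prove the following statement when $S$ is affine.

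$(*)$ *There are a fundamental stack $\mathcal W$, an étale map $f:\mathcal W\to\mathcal X$, and a locally closed substack $\mathcal X_0\ni x$, such that $\mathcal W_0=\mathcal W\times_{\mathcal X}\mathcal X_0$ is closed in $\mathcal W$ and maps isomorphically onto $\mathcal X_0$.*

We may replace $\mathcal X$ by a quasi-compact open neighbourhood of $x$.

**The residual gerbe is fundamental.** It is a gerbe over a field $\kappa$. It becomes $BH$ over a finite extension $\kappa'$, with $H$ geometrically reductive. Let $g:BH\to\mathcal G_x$ be the finite flat projection, and let $V$ be a faithful representation of $H$. Since $g^*g_*V\to V$ is surjective, the stabilizer acts faithfully on the vector bundle $g_*V$. Its frame bundle is therefore an algebraic space. Over $\kappa'$ this space becomes $\mathrm{GL}_N/H$, so it is affine by (T3).

**Stacks of finite type over $\mathbb Z$ or $\mathbb Q$.** Suppose first that $\mathcal X$ is of finite type over $\mathbb Q$, or that it is of finite type over $\mathbb Z$ and $x$ has positive characteristic. The reduced closure of $x$ is then equicharacteristic. By generic flatness of inertia, a dense open substack of it is a gerbe over an integral affine scheme [St, Tag 06RC]. The generic fibre of this gerbe is $\mathcal G_x$.

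A presentation of $\mathcal G_x$ as a fundamental stack spreads out over a dense affine open subset. This gives a fundamental, equicharacteristic, locally closed substack $\mathcal X_0\ni x$. Apply Theorem 5.1 to an open substack of $\mathcal X$ in which $\mathcal X_0$ is closed. This proves $(*)$.

If $\mathcal X$ is of finite type over $\mathbb Z$ and $x$ has characteristic $0$, apply this to $\mathcal X_{\mathbb Q}$. The data in $(*)$ are finitely presented, so they spread out over some $\mathbb Z[1/m]$.

**An arbitrary affine base.** By noetherian approximation, $\mathcal X=\mathcal X'\times_{S'}S$, where $S'$ is affine of finite type over $\mathbb Z$ and $\mathcal X'$ is of finite presentation over $S'$.

We may take $\mathcal X'$ to have affine stabilizers. Indeed, on a smooth affine presentation of $\mathcal X'$, the points with affine stabilizer form an ind-constructible set, since affineness spreads out from the generic point of any irreducible closed subset. This set contains the image of the corresponding presentation of $\mathcal X$. By [EGA IV, 8.3.4], its preimage is everything at some finite stage of the approximation.

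The image of $x$ in $\mathcal X'$ has the same geometric stabilizer as $x$. So $(*)$ holds for $\mathcal X'$, and it holds for $\mathcal X$ by base change.

**A general base.** Let $s\in|S|$ be the image of $x$. Choose an affine étale neighbourhood of $s$ whose fibre over $s$ is $\operatorname{Spec}\kappa(s)$ [St, Tag 0BBP]. Apply $(*)$ over it and compose with the projection to $\mathcal X$. We obtain an étale map $f:\mathcal W\to\mathcal X$ with $\mathcal W\times_{\mathcal X}\mathcal G_x\cong\mathcal G_x$. We also obtain a closed substack $\mathcal W_0$ containing $f^{-1}(x)$, along which $f$ is injective on stabilizer group schemes.

**Affineness.** Suppose $\mathcal X$ has affine diagonal. Let $U\to\mathcal X$ be smooth with $U$ affine. Then $\mathcal W_U=\mathcal W\times_{\mathcal X}U$ is affine over $\mathcal W$, so it is fundamental. It is also Deligne–Mumford, being étale over $U$.

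A stack with quasi-finite separated diagonal and an adequate moduli space has finite inertia [Alp, Theorem 8.3.2]. Applying this to the stacks $\mathcal W_U$ shows that the relative inertia of $f$ is finite and unramified over $\mathcal W$. The complement of its identity section therefore has closed image in $\mathcal W$, and this image misses $\mathcal W_0$. After shrinking around $\mathcal W_0$, the map $f$ is representable. Then each $\mathcal W_U$ is an affine scheme by (T3), so $f$ is affine. ∎

## 7. Moduli spaces

**Proof of Theorem B.** Either of the two conditions implies that the closed points of $\mathcal X$ have geometrically reductive stabilizers. For $\mathsf S$-complete stacks this is [AHLH, Proposition 3.47]. If $\mathcal X$ has an adequate moduli space, it holds because the residual gerbe of a closed point is a closed substack, and so is adequately affine [Alp, §9].

Since $\mathcal X$ is noetherian, every point specializes to a closed point. By Theorem A, every closed point has a fundamental étale neighbourhood that preserves its stabilizer. These two properties say that $\mathcal X$ is *locally reductive* in the sense of [AHLH].

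For locally reductive stacks of finite type with affine diagonal, [AHLH, Theorem 5.4] states, in any characteristic, that a separated adequate moduli space exists if and only if the stack is $\Theta$-reductive and $\mathsf S$-complete. The space is of finite type over $S$ by [Alp, Theorem 6.3.3]. The properness criterion is [AHLH, Proposition 3.48]. ∎

**Proof of Corollary C.** (1) Let $y\in X$ be a closed point, and let $x$ be a closed point of $\mathcal X$ above it. As above, $x$ has geometrically reductive stabilizer. Theorem A gives an affine étale map $[\operatorname{Spec}A/G]\to\mathcal X$ that is an isomorphism over $\mathcal G_x$. The unique point $w$ above $x$ is closed.

We use Luna's fundamental lemma for adequate moduli spaces [AHR2, Theorem 3.14]. It applies to a representable étale map that sends a closed point to a closed point and preserves its stabilizer. It says that, on a saturated open neighbourhood of that point, the map is the base change of an étale map of adequate moduli spaces. So after inverting an invariant function not vanishing at $w$, the map $\operatorname{Spec}A^G\to X$ is étale and
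$$[\operatorname{Spec}A/G]\cong\mathcal X\times_X\operatorname{Spec}A^G.$$
These charts cover $X$ as $y$ varies.

(2) The chart in (1) is an isomorphism over $\mathcal G_x$, so the fibre of $\operatorname{Spec}A^G\to X$ over $y$ is $\operatorname{Spec}\kappa(y)$. If $X=\operatorname{Spec}R$ with $(R,\mathfrak m)$ complete local, this étale map therefore has a section. Pulling back along the section gives $\mathcal X=[\operatorname{Spec}A'/G]$ with $A'^G=R$. The ideal $J$ of a nonempty closed substack of the closed fibre satisfies $J^G=\mathfrak m$, and $A'/J$ is an algebra over $R/\mathfrak m$. So Proposition 4.2 applies.

(3) The stack $[Y/H]$ has affine diagonal. Take an affine étale map $\mathcal W\to[Y/H]$ as in Theorem A, and put $U=\mathcal W\times_{[Y/H]}Y$. This algebraic space is an $H$-torsor over $\mathcal W$, so it is an affine scheme by (T3). The preimage in $Y$ of the residual gerbe is the orbit of $y$, so $U\to Y$ is an isomorphism over that orbit. ∎
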